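\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Nonabelian Poisson summation over function fields]{Nonabelian Poisson summation for split reductive groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Braverman and Kazhdan conjectured a Poisson summation formula for every split reductive group $G$ and representation $\rho$ of its dual group. We prove such a formula over a global function field $F$, for all $G$ and $\rho$, with ramification allowed at any place and with explicit boundary terms. We also construct a functional on the Schwartz space that is invariant under the Fourier transform and under $G(F)\times G(F)$, and that is the sum over $G(F)$ on functions compactly supported at two places. Their conjecture asks for one place in place of two. We do not obtain this, and we show that it would force certain central $L$-values to vanish.
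\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a global field and let $\Phi$ be a Schwartz function on the space $M_n(\A_F)$ of adelic matrices. If we separate the singular matrices from the others, Poisson summation reads
$$
\sum_{\gamma\in\GL_n(F)}\Phi(\gamma)+\sum_{\det\gamma=0}\Phi(\gamma)
=\sum_{\gamma\in\GL_n(F)}\widehat\Phi(\gamma)+\sum_{\det\gamma=0}\widehat\Phi(\gamma)\,.
$$
This identity drives the theory of standard $L$-functions \cite{GJ}. The sums over singular matrices are its boundary terms. The one on the left disappears when $\Phi$ is supported on invertible matrices at some place.

Braverman and Kazhdan \cite[\S 5]{BK00} predicted an identity of this shape for any split reductive group $G$ and representation $\rho$ of the dual group. In that generality the boundary terms have no evident meaning. They therefore asked for a functional on a Schwartz space of $G(\A_F)$ with three properties. It should be invariant under $G(F)$, it should be invariant under a Fourier transform attached to $\rho$, and it should be the sum over $G(F)$ on functions compactly supported at a place.

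The main evidence has come from the spaces $[P,P]\backslash G$, where Eisenstein series are available. For these a summation formula was given in \cite{BK02}, under local assumptions that remove the boundary terms. Getz and Liu \cite{GL} dropped the assumptions for the Siegel parabolic of $\mathrm{Sp}_{2n}$, and identified the boundary terms with residues. See \cite[\S 10]{Mod} for later work. In this paper we prove the analogue of their theorem for the original problem, with $G$ and $\rho$ arbitrary, when $F$ is a function field.

\subsection{The Poisson summation formula for a pair $(G,\rho)$}

Let $F$ be the function field of a smooth projective geometrically connected curve over $\mathbb F_q$. Let $G$ be a split connected reductive group over $F$, let $\sigma:G\to\GG_m$ be a character, and let $\rho:\widehat G\to\GL(V)$ be a representation. As in \cite{BK00}, we assume that the central cocharacter of $\widehat G$ dual to $\sigma$ acts on $V$ by $z\mapsto z$. There is no other hypothesis on $G$, $\rho$ or $q$.

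In \S\ref{sec:Schwartz} we construct a Schwartz space and a Fourier transform
$$
\SSS:=\bigotimes\nolimits'_v\SSS_v\,,\qquad \FF:\SSS\longrightarrow\SSS\,.
$$
The space $\SSS_v$ contains $C_c^\infty(G(F_v))$ and the basic function. The transform multiplies local zeta integrals by the $\gamma$-factors attached to $\rho$.

Let $\Omega$ be the parameter space of Langlands' spectral decomposition of $L^2(G(F)\backslash G(\A_F))$. To $f\in\SSS$ and $y\in\Omega$ we attach a global zeta function $Z_y(t,f)$, which is rational in $t$ (see \eqref{Zy}). The unit circle plays the role of the critical line. Put
\begin{equation}\label{R}
R(f):=-\int_\Omega\Big(\sum_{0<|t_0|<1}+\frac12\sum_{|t_0|=1}\Big)\mathrm{Res}_{t=t_0}\frac{Z_y(t,f)}{t}\,dy\,.
\end{equation}

\begin{thm}\label{thm:A}
For every $f\in\SSS$ one has
$$
\sum_{\gamma\in G(F)}f(\gamma)+R(\FF f)=\sum_{\gamma\in G(F)}\FF f(\gamma)+R(f)\,.
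$$
Both sums are finite. The integrand in \eqref{R} is continuous, and it is supported on finitely many compact tori.
\end{thm}

The second theorem says that the discrepancy between the two sums really lives on the boundary.

\begin{thm}\label{thm:B}
\begin{enumerate}
\item Let $f=\otimes f_v\in\SSS$. Suppose that $f_v$ and $\FF f_w$ are compactly supported for some pair of places $v\neq w$. Then for all $x,x'\in G(\A_F)$
$$
\sum_{\gamma\in G(F)}f(x^{-1}\gamma x')=\sum_{\gamma\in G(F)}\FF f(x'^{-1}\gamma x)\,.
$$
\item There is a linear functional $\Theta:\SSS\to\CC$, invariant under left and right translation by $G(F)$, such that $\Theta\circ\FF=\Theta$ and
$$
\Theta(f)=\sum_{\gamma\in G(F)}f(\gamma)
$$
whenever $f=\otimes f_v$ is compactly supported at two places.
\end{enumerate}
\end{thm}

\subsection{Earlier work, and what is not proved}

The closest earlier work is that of L.~Lafforgue \cite{LL}. He showed that over a function field automorphic transfer along $\rho$ implies a Poisson formula, with extra terms read off from the poles of spectral rational functions. Our proof of Theorem \ref{thm:A} follows his method. He did not have local parameters for general ramified representations. We take them from Genestier and V.~Lafforgue \cite{GeL}, and we take global parameters from V.~Lafforgue \cite{VL}. The depth of our results lies in these theorems and in Laumon's product formula \cite{Lau}.

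The idea of defining a Schwartz space by the poles of its Mellin transforms is taken from \cite{GL,LL}. Hsu and Yao \cite{HY} develop the local theory assuming the tempered local Langlands correspondence and a property of $\gamma$-factors. Our construction is unconditional.

Two difficulties have to be faced for a general group. The known local parameters carry no monodromy operator, and cusp forms can be non-tempered. Our contributions are a Schwartz space that gets around the first difficulty, the functional of Theorem \ref{thm:B}, which gets around the second, and the obstruction of Appendix \ref{App}.

We fall short of the full conjecture in three ways.
\begin{itemize}
\item We prove nothing over number fields.
\item Our local $L$-factors are the expected ones for unramified representations and for tempered parameters. For other representations we may allow fewer poles than expected.
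\item In Theorem \ref{thm:B}(2) we need compact support at two places.
\end{itemize}
The last gap is arithmetic in nature. We show in Appendix \ref{App} that for $\mathrm{GSp}_4$ the statement with one place forces a central $L$-value to vanish whenever a certain non-tempered cusp form exists.

\subsection{Sketch of the proof}

The spectral expansion writes $\sum f(\gamma)$ as the integral over $\Omega$ of the constant term of $Z_y(t,f)$ at $t=0$. Each $y$ has an $\ell$-adic parameter $W_y$. The functional equation of its $L$-function shows that $\sum\FF f(\gamma)$ is the integral of the constant term at $t=\infty$. Moving one contour to the other gives Theorem \ref{thm:A}.

The Schwartz space is designed so that the only poles of $Z_y(t,f)$ are those of $L(t,W_y)$. They come from the cohomology groups $H^0$ and $H^2$ of the curve, and we write $QQ'$ for the corresponding denominator. Each place at which $f$ is compactly supported contributes a factor $Q$ to the numerator. Each place at which $\FF f$ is compactly supported contributes a factor $Q'$.

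The polynomials $Q$ and $Q'$ can have common zeros when $y$ is not tempered. However, anything divisible by both $Q^2$ and $Q'^2$ is divisible by $QQ'$. This allows us to glue the two constant terms into one functional, without any information on the non-tempered spectrum.

\subsection{Outline of the paper}

In \S\ref{sec:prelim} we state the facts we use on parameters and define the local $L$-factors. The Schwartz space and Fourier transform are constructed in \S\ref{sec:Schwartz}. We locate the poles of the global zeta functions in \S\ref{sec:control}, and we prove Theorems \ref{thm:A} and \ref{thm:B} in \S\ref{sec:global}.

\subsection{Notation and measures}

A place $v$ has degree $d_v$, and $q_v:=q^{d_v}$. We give $K_v:=G(\mathcal O_v)$ volume $1$, and call a representation unramified if it has a nonzero $K_v$-fixed vector. Put $\HH_v:=C_c^\infty(G(F_v))$ and $\HH:=C_c^\infty(G(\A_F))$. We write $h^\vee(g):=h(g^{-1})$, and $\widetilde\pi$ for the contragredient of $\pi$.

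The Bernstein center $\mathcal Z_v$ of $G(F_v)$ acts on $\HH_v$ and commutes with translations \cite{Ber}. We write $z(\pi)$ for the scalar by which $z\in\mathcal Z_v$ acts on an irreducible $\pi$. If $z^\vee(\pi):=z(\widetilde\pi)$, then $(zh)^\vee=z^\vee h^\vee$.

For local or adelic $g$, define $\deg g\in\ZZ$ by $|\sigma(g)|=q^{-\deg g}$. Put $\chi_t(g):=t^{\deg g}$ and $\pi_t:=\pi\otimes\chi_t$. For a function $f$ we let $f_j$, $j\in\ZZ$, be its product with the characteristic function of $\{\deg=j\}$. Subscripts $v,w$ always denote places.

Let $\Lambda:=\CC[t,t^{-1}]$. For $a,b\in\CC(t)$ we say that $a$ is a \emph{multiple} of $b$ if $a\in b\Lambda$.

Fix a prime $\ell\nmid q$, an isomorphism $\overline\QQ_\ell\cong\CC$, and a nontrivial character $\psi$ of $F\backslash\A_F$. Additive measures are self-dual. The Weil groups of $F$ and $F_v$ are $\WW_F$ and $\WW_v$. The inertia group is $I_v$, and $\Fr_v$ is a geometric Frobenius element, which corresponds to a uniformizer.

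\section{Preliminaries on parameters}\label{sec:prelim}

\subsection{Local parameters}

The following is due to Genestier and Lafforgue \cite{GeL}. The properties listed are in \cite[Theorem I.9.6]{FS}, and the two constructions agree by \cite{LH}.

\begin{thm}\label{thm:local}
Let $M$ be a split reductive group over $F_v$. To each irreducible smooth representation $\pi$ of $M(F_v)$ is attached a conjugacy class of smooth semisimple homomorphisms $\varphi_\pi:\WW_v\to\widehat M(\CC)$. This assignment has the following properties.
\begin{enumerate}
\item For tori it is local class field theory.
\item It is compatible with twisting by characters.
\item If $\pi$ is a subquotient of the normalized induction of an irreducible representation $\tau$ of a Levi subgroup, then $\varphi_\pi$ is $\varphi_\tau$ followed by the inclusion of dual groups.
\item The parameter $\varphi_{\widetilde\pi}$ is $\varphi_\pi$ followed by the Chevalley involution.
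\end{enumerate}
\end{thm}

For a Weil--Deligne representation $U=(r,N)$ of $\WW_v$ put
$$
L(t,U):=\det\big(1-q_v^{-1/2}t^{d_v}r(\Fr_v)\mid(\ker N)^{I_v}\big)^{-1}\,.
$$
This is the usual $L$-factor at $\frac12+s$, where $t=q^{-s}$. We normalize the monomial $\varepsilon(t,U)=\varepsilon(t,U,\psi_v)$ in the same way. We use the standard fact that
\begin{equation}\label{gamma}
\gamma(t,U):=\varepsilon(t,U)\frac{L(t^{-1},U^\vee)}{L(t,U)}\quad\text{is independent of }N
\end{equation}
(see \cite[\S 4.1]{Tate} for the definitions from which this follows).

Let $\pi$ be an irreducible representation of $G(F_v)$. The possible monodromy operators for $\varphi_\pi$ form the vector space
$$
\mathcal N_\pi:=\{N\in\mathrm{Lie}\,\widehat G:\mathrm{Ad}(\varphi_\pi(w))N=|w|N\text{ for all }w\in\WW_v\}\,.
$$
For $N\in\mathcal N_\pi$ put $U_{\pi,N}:=(\rho\circ\varphi_\pi,d\rho(N))$. The factor $\gamma(t,\pi):=\gamma(t,U_{\pi,N})$ does not depend on $N$.

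\begin{lem}\label{lem:generic}
The function $L(t,U_{\pi,N})$ takes a single value $L^{\mathrm{gen}}(t,\pi)$ for $N$ in a nonempty Zariski open subset of $\mathcal N_\pi$. This value is a multiple of $L(t,U_{\pi,N'})$ for every $N'\in\mathcal N_\pi$.
\end{lem}

\begin{proof}
Decompose $V^{I_v}$ into eigenspaces $V_\alpha$ of Frobenius. Then $L(t,U_{\pi,N})^{-1}$ is the product of the polynomials $1-q_v^{-1/2}\alpha t^{d_v}$, each raised to the power $\dim\ker(d\rho(N)|V_\alpha)$. Each of these dimensions attains its minimum on a nonempty open set.
\end{proof}

\begin{defn}\label{def:L}
Put $L(t,\pi):=L(t,U_{\pi,0})$ if $\pi$ is unramified, and $L(t,\pi):=L^{\mathrm{gen}}(t,\pi)$ otherwise.
\end{defn}

The Chevalley involution carries $\rho$ to its dual and $\mathcal N_\pi$ to $\mathcal N_{\widetilde\pi}$. Moreover $\widetilde\pi$ is unramified if and only if $\pi$ is. Hence \eqref{gamma} gives
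\begin{equation}\label{unit}
\gamma(t,\pi)\,\frac{L(t,\pi)}{L(t^{-1},\widetilde\pi)}\in\Lambda^\times\,.
\end{equation}

\subsection{Global parameters}

\begin{thm}[V.~Lafforgue \cite{VL}, Genestier--Lafforgue \cite{GeL}]\label{thm:global}
Let $M$ be a split reductive group over $F$ with center $Z$. Let $\tau$ be an irreducible cuspidal automorphic representation of $M(\A_F)$ that is trivial on a cocompact lattice in $Z(F)\backslash Z(\A_F)$. There is a continuous homomorphism $\varphi$ from the absolute Galois group of $F$ to $\widehat M(E)$, with $E/\QQ_\ell$ finite, having the following properties. It is unramified wherever $\tau$ is. For every $v$, the semisimplification of $\varphi|_{\WW_v}$ is $\varphi_{\tau_v}$.
\end{thm}

For the first property, apply \cite{VL} with a level divisible only by the places at which $\tau$ ramifies.

By an \emph{$\ell$-adic representation} $W$ of $\WW_F$ we mean a direct sum of twists, by characters of the form $c^{\deg}$, of continuous Galois representations that are unramified almost everywhere. Let $W_v$ be the Frobenius semisimple Weil--Deligne representation at $v$, and put $L(t,W):=\prod_vL(t,W_v)$. Let $W^0\subset W$ be the subspace fixed by the geometric Galois group, and set
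$$
Q(t,W):=\det\big(1-q^{-1/2}t\,\Fr\mid W^0\big)\,.
$$

\begin{thm}[Grothendieck, Laumon; see \cite{Del,Lau}]\label{thm:GrL}
The power series $L(t,W)$ is a rational function. It is a multiple of $Q(t,W)^{-1}Q(t^{-1},W^\vee)^{-1}$, and
$$
L(t,W)=\prod_v\varepsilon(t,W_v)\cdot L(t^{-1},W^\vee)\,.
$$
\end{thm}

Up to monomials, the two polynomials in the denominator are the contributions of $H^0$ and $H^2$ to the trace formula.

\begin{lem}\label{lem:Q}
For every $v$, the polynomial $L(t,W_v)^{-1}$ is a multiple of $Q(t,W)$.
\end{lem}

\begin{proof}
The space $W^0$ lies in the inertia invariants at $v$, and $\Fr_v$ acts on it as $\Fr^{d_v}$. Now use the fact that $1-x$ divides $1-x^{d_v}$.
\end{proof}

\section{The Schwartz space}\label{sec:Schwartz}

\subsection{The local space}

Fix $v$. For irreducible $\pi$ put
$$
P_v(\pi):=L(1,U_{\pi,0})^{-1},\qquad e_v(\pi):=\varepsilon(1,U_{\pi,0})\,.
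$$
Here the argument $1$ is the value of $t$.

By Theorem \ref{thm:local}(3) these depend only on the supercuspidal support of $\pi$. By Theorem \ref{thm:local}(2), as the support moves through its unramified twists, $\rho\circ\varphi_\pi$ is a direct sum of fixed representations twisted by unramified characters that vary algebraically. Thus $P_v$ and $e_v$ are regular functions on the Bernstein variety, that is, elements of $\mathcal Z_v$. The element $e_v$ is a unit.

Our assumption on $\rho$ gives $P_v(\pi_t)=L(t,U_{\pi,0})^{-1}$ and $e_v(\pi_t)=\varepsilon(t,U_{\pi,0})$. Therefore
\begin{equation}\label{gammaP}
\gamma(t,\pi)=e_v(\pi_t)\,\frac{P_v(\pi_t)}{P_v(\widetilde\pi_{1/t})}\,.
\end{equation}

Write $P_v(\pi_t)=1+\sum_{k=1}^{\dim V}P_{v,k}(\pi)t^{kd_v}$, with $P_{v,k}\in\mathcal Z_v$. Then $P_{v,k}(\pi_t)=t^{kd_v}P_{v,k}(\pi)$. Since irreducible representations separate the elements of $\HH_v$, the operator $P_{v,k}$ raises the degree of a homogeneous function by $kd_v$. So for $h\in\HH_v$ the series
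$$
P_v^{-1}h:=\sum_{m\geq0}(1-P_v)^mh
$$
defines a function $f$ on $G(F_v)$. Each $f_j$ lies in $\HH_v$, and $f_j=0$ for $j$ sufficiently negative. The function $f$ is bi-invariant under any compact open subgroup that fixes $h$ on both sides. It determines $h=P_vf$. Its zeta integral is
$$
Z(t,f,\pi):=\sum_jt^j\pi(f_j)=P_v(\pi_t)^{-1}\pi_t(h)\,,
$$
a finite rank operator depending rationally on $t$.

\begin{defn}
The \emph{Schwartz space} $\SSS_v$ is the set of $f\in P_v^{-1}\HH_v$ such that, for every irreducible $\pi$, all matrix coefficients of $Z(t,f,\pi)$ are multiples of $L(t,\pi)$. The \emph{basic function} is $b_v:=P_v^{-1}\one_{K_v}$. The \emph{Fourier transform} is
$$
\FF(P_v^{-1}h):=P_v^{-1}\big((e_vh)^\vee\big)\,.
$$
\end{defn}

These normalizations differ from those of \cite{BK00} by a power of $|\sigma|$, which does not affect sums over $G(F)$. The whole space $P_v^{-1}\HH_v$ would be too large for Theorem \ref{thm:B}. For the Steinberg representation of $\GL_2$, for example, it allows a pole that compact support at other places does not remove.

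\begin{prop}\label{prop:local}
The space $\SSS_v$ has the following properties.
\begin{enumerate}
\item It is stable under left and right translation. It contains $\HH_v$, and it contains $P_v^{-1}h$ for every right $K_v$-invariant $h\in\HH_v$.
\item For $f\in\SSS_v$ and irreducible $\pi$ one has
\begin{equation}\label{localFE}
{}^{\mathrm t}Z(t^{-1},\FF f,\widetilde\pi)=\gamma(t,\pi)\,Z(t,f,\pi)\,.
\end{equation}
\item The operator $\FF$ is an automorphism of $\SSS_v$, and $\FF^2$ preserves $\HH_v$. It sends $g\mapsto f(x^{-1}gx')$ to $g\mapsto\FF f(x'^{-1}gx)$. If $\psi_v$ is unramified then $\FF b_v=b_v$.
\item Suppose that $\pi$ is unramified, or that $L(t,\pi)$ and $L(t^{-1},\widetilde\pi)$ have no common pole. Then the matrix coefficients of the $Z(t,f,\pi)$, for $f\in\SSS_v$, generate $L(t,\pi)\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) A translation multiplies $Z(t,f,\pi)$ by a power of $t$ and by operators independent of $t$. The space contains $\HH_v$ because $L(t,\pi)^{-1}$ is a polynomial. If $h$ is right $K_v$-invariant then $\pi_t(h)=0$ unless $\pi$ is unramified. In that case $L(t,\pi)=P_v(\pi_t)^{-1}$.

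(2) The transpose of $\widetilde\pi_{1/t}(h^\vee)$ is $\pi_t(h)$. So for $f=P_v^{-1}h$ the left side of \eqref{localFE} is $P_v(\widetilde\pi_{1/t})^{-1}e_v(\pi_t)\pi_t(h)$. Now apply \eqref{gammaP}.

(3) By \eqref{localFE} and \eqref{unit} we have $\FF\SSS_v\subset\SSS_v$. The operator $\FF^2$ is multiplication by $e_ve_v^\vee\in\mathcal Z_v$. The value of this element at $\pi$ is $\det(\rho\circ\varphi_\pi)(-1)=\pm1$. Hence $\FF^4=1$, and $\FF^2$ preserves $\HH_v$. The assertion on translations holds because $\mathcal Z_v$ commutes with them. If $\psi_v$ and $\pi$ are unramified then $e_v(\pi)=1$, by Theorem \ref{thm:local}(1),(3). Thus $e_v\one_{K_v}=\one_{K_v}$.

(4) In the first case use $b_v$. In the second, $\HH_v$ contributes $\Lambda$, and $\FF^{-1}\HH_v$ contributes $\gamma(t,\pi)^{-1}\Lambda$. By \eqref{unit} these generate $L(t,\pi)\Lambda$.
\end{proof}

The second condition in (4) holds when $\varphi_\pi$ can be completed to a tempered Weil--Deligne parameter. Indeed, the $L$-factor of such a parameter has its poles in $|t|>1$, and that of its dual, evaluated at $t^{-1}$, has its poles in $|t|<1$. So there is no cancellation in $\gamma(t,\pi)$, and by Lemma \ref{lem:generic} the tempered $L$-factor equals $L^{\mathrm{gen}}(t,\pi)$.

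\subsection{The adelic space}

Let $\SSS$ be the restricted tensor product of the $\SSS_v$ with respect to the $b_v$, and let $\FF$ be the tensor product of the local transforms. For $h=\otimes h_v\in\HH$ put
$$
\LL h:=\otimes P_v^{-1}h_v,\qquad eh:=\otimes e_vh_v\,,
$$
and extend linearly. Every $f\in\SSS$ equals $\LL h$ for a unique $h\in\HH$, and then $\FF f=\LL((eh)^\vee)$.

The function $b_v-\one_{K_v}$ is supported in degrees $\geq d_v$, and only finitely many places have degree below a given bound. It follows that each $f_j$ lies in $\HH$, and that $f_j=0$ for $j$ sufficiently negative. All the $f_j$ are bi-invariant under one compact open subgroup. Since $G(F)$ lies in degree $0$, the sum
$$
\Sigma(f):=\sum_{\gamma\in G(F)}f(\gamma)=\sum_{\gamma\in G(F)}f_0(\gamma)
$$
is finite.

\section{Analytic control of the global zeta functions}\label{sec:control}

\subsection{The spectral expansion}

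We recall Langlands' spectral decomposition over function fields \cite{Mor}, \cite[Chapter VI]{MW}. Let $\Omega$ be the set of pairs $y=(P,\tau)$. Here $P$ is a standard parabolic subgroup with Levi subgroup $M$, and $\tau$ is an isotypic component of the discrete automorphic spectrum of $M$ with unitary central character.

The compact torus of unitary characters of $M(\A_F)/M(\A_F)^1$ acts on the pairs with a given $P$. Its orbits are compact tori, and $\Omega$ is their disjoint union. Let $I_y$ be the unitary representation of $G(\A_F)$ induced from $\tau$, and let $E(g,u)$ be the Eisenstein series attached to $u\in I_y$. Complex conjugation defines an involution $y\mapsto\bar y$ of $\Omega$, and $I_{\bar y}\cong\widetilde I_y$.

Let $h\in\HH$ be bi-invariant under a compact open subgroup $K$. The space $I_y^K$ is finite dimensional, and it vanishes outside finitely many orbits. Put
$$
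k_h(y):=\sum_uE(1,I_y(h)u)\,\overline{E(1,u)}\,,
$$
where $u$ runs over an orthonormal basis of $I_y^K$. This is a continuous function of $y$, independent of $K$. There is a measure $dy$, a multiple of Haar measure on each orbit and invariant under $y\mapsto\bar y$, such that
\begin{equation}\label{spec}
\sum_{\gamma\in G(F)}h(\gamma)=\int_\Omega k_h(y)\,dy\,.
\end{equation}

\begin{lem}\label{lem:k}
One has $k_{h^\vee}(\bar y)=k_h(y)$. The number $k_h(y)$ is unchanged when $h$ is translated on either side by an element of $G(F)$.
\end{lem}

\begin{proof}
By unitarity, the matrix of $I_{\bar y}(h^\vee)$ in the basis $\{\bar u\}$ is the transpose of the matrix of $I_y(h)$ in the basis $\{u\}$. Also $E(g,\bar u)=\overline{E(g,u)}$. This proves the first assertion. Left invariance follows from $E(\gamma,u)=E(1,u)$. Right invariance then follows from the first assertion.
\end{proof}

For $f\in\SSS$ define the formal Laurent series
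\begin{equation}\label{Zy}
Z_y(t,f):=\sum_jk_{f_j}(y)\,t^j\,.
\end{equation}
For a rational function $a(t)$, let $\mathrm{CT}_0\,a$ and $\mathrm{CT}_\infty\,a$ be the constant terms of its expansions at $0$ and at $\infty$. We show below that $Z_y(t,f)$ is rational. Applying \eqref{spec} to $f_0$ then gives
\begin{equation}\label{CT0}
\Sigma(f)=\int_\Omega\mathrm{CT}_0\,Z_y(t,f)\,dy\,.
\end{equation}

\subsection{The functional equation}

\begin{lem}\label{lem:W}
For each $y\in\Omega$ there is an $\ell$-adic representation $W_y$ of $\WW_F$ with the following properties.
\begin{enumerate}
\item Let $\Pi=\otimes\Pi_v$ be an irreducible constituent of $I_y$. For every $v$ one has $W_{y,v}\cong U_{\Pi_v,N}$ for some $N\in\mathcal N_{\Pi_v}$. If $\Pi_v$ is unramified then $N=0$.
\item There is a decomposition $W_y=\bigoplus_\mu W_\mu$ with the following property. For $y'$ in the orbit of $y$ one can take $W_{y'}=\bigoplus_\mu W_\mu\otimes c_\mu^{\deg}$, where the $c_\mu$ have absolute value $1$ and are given by characters of the torus acting on the orbit.
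\end{enumerate}
\end{lem}

\begin{proof}
Let $y=(P,\tau)$. By \cite[Proposition 2]{Lan}, the irreducible representation underlying $\tau$ is a constituent of a representation induced from a cuspidal representation $\tau_0$ of a standard Levi subgroup $M_0\subset M$.

The group of characters of $M_0(\A_F)/M_0(\A_F)^1$ is the connected center $Z(\widehat M_0)^\circ$. A cocompact lattice in the adelic center of $M_0$, modulo rational points, embeds in this quotient. So we can write $\tau_0=\tau_1\otimes\chi$, where $\tau_1$ is trivial on the lattice and $\chi$ corresponds to some $z\in Z(\widehat M_0)^\circ$. Let $\varphi_1$ be given by Theorem \ref{thm:global} for $\tau_1$. Put
$$
\varphi:=\varphi_1\cdot z^{\deg},\qquad W_y:=\rho\circ\varphi\,.
$$
Decomposing $V$ under $Z(\widehat M_0)^\circ$ shows that $W_y$ is an $\ell$-adic representation in our sense.

Each $\Pi_v$ is a subquotient of the representation induced from $\tau_{0,v}$. By Theorems \ref{thm:local} and \ref{thm:global}, the semisimplification of $\varphi|_{\WW_v}$ is $\varphi_{\Pi_v}$. The monodromy theorem, applied in $\widehat G$, supplies $N\in\mathcal N_{\Pi_v}$. If $\Pi_v$ is unramified then so is $\tau_{0,v}$, by the Iwasawa decomposition. In that case $\varphi$ is unramified at $v$, and $N=0$. This proves (1).

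Moving $y$ in its orbit multiplies $z$ by an element of the maximal compact subgroup of $Z(\widehat M)^\circ$. For (2), decompose $V$ under $Z(\widehat M)^\circ$.
\end{proof}

Each $\mathcal Z_v$ acts on $I_y\otimes\chi_t$ by a character. Let $P_v(t,y)$ and $e_v(t,y)$ be the values of this character on $P_v$ and $e_v$, and put
$$
\LL(t,y):=\prod_vP_v(t,y)^{-1},\qquad e(t,y):=\prod_ve_v(t,y)\,.
$$
For $f=\LL h$ we then have
\begin{equation}\label{Zfactor}
Z_y(t,f)=\LL(t,y)\sum_jk_{h_j}(y)\,t^j\,,
\end{equation}
and the last sum is finite.

\begin{prop}\label{prop:FE}
Let $f\in\SSS$. Then $Z_y(t,f)$ is a rational function of $t$, and
$$
Z_{\bar y}(t,\FF f)=Z_y(t^{-1},f)\,.
$$
There is a finite set of circles centered at $0$, depending only on $f$, that contains all poles in $\CC^\times$ of all the $Z_y(t,f)$. Away from these circles $Z_y(t,f)$ is continuous in $(y,t)$.
\end{prop}

\begin{proof}
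By Lemma \ref{lem:W}(1), the product $\LL(t,y)$ is obtained from $L(t,W_y)$ by replacing each monodromy operator with $0$. This changes only finitely many factors, so $\LL(t,y)$ is rational. By Theorem \ref{thm:local}(4), the product $\LL(t,\bar y)$ is obtained from $L(t,W_y^\vee)$ in the same way. The replacement does not change any $\gamma$-factor, by \eqref{gamma}. So Theorem \ref{thm:GrL} gives
\begin{equation}\label{LFE}
\LL(t,y)=e(t,y)\,\LL(t^{-1},\bar y)\,.
\end{equation}

Write $f=\LL h$, so that $\FF f=\LL((eh)^\vee)$. By \eqref{Zfactor} and Lemma \ref{lem:k},
$$
Z_{\bar y}(t,\FF f)=\LL(t,\bar y)\sum_jk_{(eh)_j}(y)\,t^{-j}
=\LL(t,\bar y)\,e(t^{-1},y)\sum_jk_{h_j}(y)\,t^{-j}\,.
$$
By \eqref{LFE} this is $Z_y(t^{-1},f)$.

Only finitely many orbits contribute to \eqref{Zfactor}. On each of them, Lemma \ref{lem:W}(2) shows that $\LL(t,y)$ is a product of fixed rational functions evaluated at the points $c_\mu t$, with $|c_\mu|=1$. The remaining assertions follow.
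\end{proof}

Combining the proposition with \eqref{CT0} and the invariance of $dy$ under conjugation, we obtain
\begin{equation}\label{CTinf}
\Sigma(\FF f)=\int_\Omega\mathrm{CT}_\infty\,Z_y(t,f)\,dy\,.
\end{equation}

\subsection{The poles}

Abbreviate
$$
Q_y:=Q(t,W_y),\qquad Q'_y:=Q(t^{-1},W_y^\vee)\,.
$$

\begin{prop}\label{prop:poles}
Let $f=\otimes f_v\in\SSS$. Let $S$ and $S'$ be disjoint finite sets of places, possibly empty. Suppose that $f_v\in\HH_v$ for $v\in S$, and that $\FF f_v\in\HH_v$ for $v\in S'$. Then for every $y\in\Omega$,
$$
Z_y(t,f)\ \text{is a multiple of}\ Q_y^{\,|S|-1}\,(Q'_y)^{|S'|-1}\,.
$$
\end{prop}

\begin{proof}
The representation $I_y$ is unitary and admissible, so it is a direct sum of irreducible representations. Only finitely many of them have vectors fixed by the level of $f$. Thus $Z_y(t,f)$ is a finite linear combination, with coefficients independent of $t$, of products over $v$ of matrix coefficients of the operators $Z(t,f_v,\Pi_v)$. Here $\Pi$ runs over the constituents of $I_y$.

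For such a $\Pi$ put
$$
A_v:=L(t,W_{y,v})^{-1}Z(t,f_v,\Pi_v)\,.
$$
We claim that $L(t,\Pi_v)$ is a multiple of $L(t,W_{y,v})$. If $\Pi_v$ is unramified the two are equal, by Lemma \ref{lem:W}(1). Otherwise the claim follows from Lemma \ref{lem:W}(1) and Lemma \ref{lem:generic}. By the definition of $\SSS_v$, the matrix coefficients of $A_v$ therefore lie in $\Lambda$. For almost all $v$, the operator $A_v$ is the projection onto the $K_v$-fixed line.

If $v\in S$, the matrix coefficients of $Z(t,f_v,\Pi_v)$ lie in $\Lambda$. So those of $A_v$ are multiples of $Q_y$, by Lemma \ref{lem:Q}.

If $v\in S'$, then \eqref{localFE} and \eqref{gamma} give
$$
A_v=\varepsilon(t,W_{y,v})^{-1}\,L(t^{-1},W_{y,v}^\vee)^{-1}\cdot{}^{\mathrm t}Z(t^{-1},\FF f_v,\widetilde\Pi_v)\,.
$$
The last factor has coefficients in $\Lambda$. Applying Lemma \ref{lem:Q} to $W_y^\vee$, we see that the matrix coefficients of $A_v$ are multiples of $Q'_y$.

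Hence $Z_y(t,f)$ is a multiple of $L(t,W_y)\,Q_y^{|S|}(Q_y')^{|S'|}$. Theorem \ref{thm:GrL} completes the proof.
\end{proof}

Taking $S$ and $S'$ empty shows that $y$ contributes to $R(f)$ only if $W_y$ or its dual has a nonzero geometric invariant.

\section{The global summation formula}\label{sec:global}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Proposition \ref{prop:FE} we can choose $r<1$ so that none of the functions $Z_y(t,f)$ and $Z_y(t,\FF f)$ has a pole with $r\leq|t|<1$ or $1<|t|\leq r^{-1}$. Put
$$
C(f):=\frac12\int_\Omega\Big(\oint_{|t|=r}+\oint_{|t|=r^{-1}}\Big)Z_y(t,f)\,\frac{dt}{2\pi it}\,dy\,,
$$
and define $C(\FF f)$ likewise.

For a sufficiently small circle, independent of $y$, the constant term $\mathrm{CT}_0\,Z_y(t,f)$ is the integral of $Z_y(t,f)\,dt/2\pi it$ over that circle. By the residue theorem, the integrand in \eqref{R} is then a combination of integrals over three fixed circles. In particular it is continuous in $y$. Moreover \eqref{CT0} gives
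$$
\Sigma(f)=C(f)+R(f)\,.
$$
In the same way $\Sigma(\FF f)=C(\FF f)+R(\FF f)$.

Finally, substitute $(y,t)\mapsto(\bar y,t^{-1})$ and apply Proposition \ref{prop:FE}. This shows that $C(\FF f)=C(f)$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
(1) The hypothesis is preserved by translation. By Proposition \ref{prop:local}(3) we may therefore assume that $x=x'=1$. Apply Proposition \ref{prop:poles} with $S=\{v\}$ and $S'=\{w\}$. It shows that $Z_y(t,f)\in\Lambda$ for all $y$. The two constant terms of a Laurent polynomial agree, so \eqref{CT0} and \eqref{CTinf} give $\Sigma(f)=\Sigma(\FF f)$.

(2) Let $\mathcal U$ be the image of the linear map
$$
\mathbf Z:\SSS\longrightarrow\prod_{y\in\Omega}\CC(t),\qquad f\longmapsto\big(Z_y(t,f)\big)_y\,.
$$
Translation by $G(F)$ preserves degrees. So by Lemma \ref{lem:k} the map $\mathbf Z$ is invariant under $G(F)\times G(F)$.

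By Proposition \ref{prop:FE} we have $\mathbf Z\circ\FF=\iota\circ\mathbf Z$, where $\iota$ is the involution of $\mathcal U$ given by $(\iota u)_y(t):=u_{\bar y}(t^{-1})$. Define a functional on $\mathcal U$ by
$$
\lambda(u):=\int_\Omega\mathrm{CT}_0\,u_y\,dy\,.
$$
Then $\lambda\circ\mathbf Z=\Sigma$, and $\lambda(\iota u)=\int_\Omega\mathrm{CT}_\infty\,u_y\,dy$.

Let $\SSS^{(2)}\subset\SSS$ be the span of the pure tensors that are compactly supported at two places. Put $\mathcal U^+:=\mathbf Z(\SSS^{(2)})$ and $\mathcal U^-:=\iota\,\mathcal U^+=\mathbf Z(\FF\SSS^{(2)})$. Proposition \ref{prop:poles}, with $|S|=2$ and $S'$ empty, shows that
$$
u_y\in\frac{Q_y}{Q'_y}\,\Lambda\qquad\text{for }u\in\mathcal U^+\,.
$$
Since $\FF^2$ preserves each $\HH_v$, the same proposition with $S$ empty and $|S'|=2$ shows that
$$
u_y\in\frac{Q'_y}{Q_y}\,\Lambda\qquad\text{for }u\in\mathcal U^-\,.
$$

Now let $u\in\mathcal U^+\cap\mathcal U^-$. For each $y\in\Omega$ and $t_0\in\CC^\times$ we obtain
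$$
\mathrm{ord}_{t_0}u_y\ \geq\ \big|\,\mathrm{ord}_{t_0}Q_y-\mathrm{ord}_{t_0}Q'_y\,\big|\ \geq\ 0\,.
$$
Thus every $u_y$ is a Laurent polynomial, and $\lambda(u)=\lambda(\iota u)$.

It follows that there is a functional on $\mathcal U^++\mathcal U^-$ that equals $\lambda$ on $\mathcal U^+$ and $\lambda\circ\iota$ on $\mathcal U^-$. Extend it linearly to a functional $\lambda_0$ on $\mathcal U$, and put
$$
\Theta:=\tfrac12\,(\lambda_0+\lambda_0\circ\iota)\circ\mathbf Z\,.
$$
This is invariant under $G(F)\times G(F)$ and under $\FF$. If $u\in\mathcal U^+$ then $\lambda_0(u)=\lambda(u)$ and $\lambda_0(\iota u)=\lambda(\iota^2u)=\lambda(u)$. Hence $\Theta=\Sigma$ on $\SSS^{(2)}$.
\end{proof}

\appendix

\section{Compact support at a single place}\label{App}

We show here that replacing two places by one in Theorem \ref{thm:B}(2) has consequences for cusp forms. Assume that $\sigma$ generates the character group of $G$, and put $K:=\prod_vK_v$. For an automorphic representation $\pi$ that is unramified everywhere, put $L(t,\pi):=\prod_vL(t,\pi_v)$.

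\begin{prop}\label{prop:obstruction}
Suppose that there is a functional $\Theta$ on $\SSS$ that is invariant under $\FF$ and under left translation by $G(F)$, and that equals $\Sigma$ on pure tensors compactly supported at one place. Let $\pi$ be a unitary cuspidal representation of $G(\A_F)$ that is unramified everywhere, and let $v$ be a place. Let $m\in\Lambda$ be a least common multiple of $L(t,\pi_v)^{-1}$ and $L(t^{-1},\widetilde\pi_v)^{-1}$. Then $m(t)L(t,\pi)$ is a Laurent polynomial.
\end{prop}

\begin{proof}
Put $\theta_h(g):=\sum_{\gamma\in G(F)}h(\gamma g)$. The map $h\mapsto\theta_h$ sends the right $K$-invariant elements of $\HH$ onto $C_c(G(F)\backslash G(\A_F)/K)$. Its kernel is spanned by differences of left $G(F)$-translates.

Let $\phi\ne0$ be a $K$-fixed cusp form in $\pi$. For a formal series $p=\sum_jp_jt^j$ put $a_p:=\sum_jp_j\overline{\phi_j}$. If $p\in\Lambda$ then $a_p$ has compact support modulo $G(F)$, by Harder's theorem \cite{Har}. Since $\phi$ is a Hecke eigenfunction, for $z$ in any $\mathcal Z_w$ we have
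\begin{equation}\label{Hecke}
\theta_h=a_p\quad\Longrightarrow\quad\theta_{zh}=a_{z(\pi_t)p}\,.
\end{equation}

Write $m=P_v(\pi_t)\,p=P_v^\vee(\pi_t)\,p'$ with $p,p'\in\Lambda$. Choose right $K$-invariant $h,h'\in\HH$ with $\theta_h=a_p$ and $\theta_{h'}=a_{p'}$. By Proposition \ref{prop:local}(1), the functions
$$
f:=\LL(P_vh),\qquad f':=\LL(P_v^\vee h')
$$
lie in $\SSS$. Both $f$ and $\FF f'$ are sums of pure tensors compactly supported at $v$.

By \eqref{Hecke}, the function $P_vh-P_v^\vee h'$ is in the kernel of $\theta$. Hence $\Theta$ takes the same value on $f$ and $f'$, and on their right translates by any $g\in G(\A_F)$. The assumptions on $\Theta$ turn this into
$$
\theta_f(g)=\theta_{(\FF f')^\vee}(g)\,.
$$
By \eqref{Hecke}, the left side is $a_{p_0}(g)$, where $p_0$ is the expansion of $m(t)L(t,\pi)$ at $0$. By \eqref{Hecke} and \eqref{LFE}, the right side is $a_{p_\infty}(g)$, where $p_\infty$ is the expansion of the same function at $\infty$.

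The coefficients of $p_0$ and $p_\infty$ therefore agree in any degree $j$ with $\phi_j\neq0$. Replacing $m$ by $t^km$ for all $k\in\ZZ$, we see that they agree in every degree. So $m(t)L(t,\pi)$ is a Laurent polynomial.
\end{proof}

For example, let $G=\mathrm{GSp}_4$ and let $\rho$ be the four-dimensional representation. Suppose that $\pi$ is as in the proposition and is of Saito--Kurokawa type. In the usual variable $s$ this means that, Euler factor by Euler factor,
$$
L(s,\pi,\rho)=L(s,\tau)\,\zeta_F(s+\tfrac12)\,\zeta_F(s-\tfrac12)
$$
for a cuspidal representation $\tau$ of $\mathrm{PGL}_2(\A_F)$. The two zeta factors give a double pole at $s=\frac12$. Since $\tau$ is tempered by Drinfeld's theorem, $m$ has only a simple zero there. So a functional as in Proposition \ref{prop:obstruction} forces
$$
L(\tfrac12,\tau)=0\,.
$$
The proof uses only the basic functions and their translates. The same conclusion therefore holds for any Schwartz space containing them.

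\end{document}
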